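\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PU}{PU}

\def\B{\mathbb{B}}
\def\C{\mathbb{C}}
\def\Pl{\mathbb{P}^1}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\Sy{\mathfrak{S}}

\title{Families of curves of maximal variation over compact ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that, for $g=17$ and for every $g\geq 57$, some compact quotient of the two-dimensional complex ball carries a family of smooth projective curves of genus $g$ whose moduli map is generically finite. Known rigidity theorems exclude such families on compact quotients of all bounded symmetric domains other than balls. The main step is the construction of a surjective morphism from a finite covering of a Deligne--Mostow orbifold onto a Kodaira fibration.
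\end{abstract}

\section{Introduction}

Varieties are complex and irreducible. Let $S$ be a smooth projective variety and let $g\geq 2$. By a \emph{family of curves} of genus $g$ over $S$ we mean a smooth projective morphism $\mathcal C\to S$ whose fibers are connected curves of genus $g$; in particular, no singular fiber is allowed. Such a family defines a morphism from $S$ to the coarse moduli space $M_g$. It has \emph{maximal variation} if the image of this morphism has dimension $\dim S$. The total space of a family of maximal variation over a curve is a \emph{Kodaira fibration}.

\bigskip

A \emph{compact ball quotient} is a variety $\Gamma\backslash\B^n$, where $\B^n\subset\C^n$ is the unit ball and $\Gamma\subset\PU(n,1)$ is a torsion-free cocompact lattice. It is \emph{arithmetic} if $\Gamma$ is. By theorems recalled below, these are the only compact quotients of bounded symmetric domains which can carry a family of curves of maximal variation. For $n=1$, such families were constructed by Kodaira, Atiyah and Parshin \cite{Kod,Ati,Par}. As far as we know, it has remained open whether one exists for any $n\geq 2$. We answer this question.

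\begin{thm}\label{thm:main}
Let $g=17$ or $g\geq 57$. There is an arithmetic compact ball quotient of dimension $2$ which carries a family of curves of genus $g$ of maximal variation.
\end{thm}

Every Kodaira fibration has a finite \'etale covering which carries a family of maximal variation (Section \ref{section:parshin}). So the problem is to map a ball quotient onto a Kodaira fibration, and Theorem \ref{thm:main} will follow from the next statement.

\begin{thm}\label{thm:dom}
There exist an arithmetic compact ball quotient $Y$ of dimension $2$, a Kodaira fibration $X$ with fibers of genus $6$, and a surjective morphism $Y\to X$.
\end{thm}

The surface $X$ is a covering of $C\times C$, for a curve $C$ of genus $2$, with ramification of order $2$ over the diagonal. A morphism to $C\times C$ lifts to $X$, after a finite \'etale covering of its source, as soon as the pull-back of the diagonal has even multiplicities (Lemma \ref{lem:lift}). To find such a morphism, we start from the Deligne--Mostow lattice of weights $\frac1{12}(5,5,8,3,3)$. A finite covering of the associated orbifold has two morphisms $u,v$ to an elliptic curve such that the zero divisors of $u$, $v$ and $u-v$ have even multiplicities. This evenness passes to a branched covering $C$ of the elliptic curve provided that $u$ and $v$ have finitely many common zeros (Proposition \ref{prop:genus2}). The obvious choice of $u$ and $v$ fails this last condition. We obtain it by dividing both maps by the endomorphism $1-e^{2\pi i/3}$ of the elliptic curve (Proposition \ref{prop:uv}).

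\bigskip

Earlier work on the question gives obstructions. Hain \cite[\S 4]{Hain} proved that a simple locally symmetric variety carrying a non-constant family of smooth curves of genus at least $3$ is a quotient of a ball, and noted that his method does not handle that case. Liu, Sun, Yang and Yau \cite[Corollary 1.6]{LSYY} reached the same conclusion for compact quotients of irreducible domains through Hermitian metric rigidity. More generally, homomorphisms from irreducible lattices of higher rank to mapping class groups have finite image \cite{KM,FMas}, and Arakelov's rigidity theorem \cite{Ara} rules out maximal variation over a product. In the other direction, some ball quotients of dimension at least $2$ map onto curves of genus at least $2$ \cite{Liv,Der}. This yields non-constant families on their finite \'etale coverings, but the moduli maps of those families have one-dimensional image.

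\bigskip

Several ingredients of our construction have precedents. Stover \cite{Sto} related Deligne--Mostow surfaces to products of curves, in connection with Gromov's question on varieties dominated by ball quotients. The use of configurations of elliptic curves on the square of $\C/\Z[e^{2\pi i/3}]$ in the study of ball quotients goes back to Hirzebruch \cite{Hir}. Combining isogenies with Abhyankar's lemma in order to dominate one curve by an \'etale covering of another is an idea of Bogomolov and Tschinkel \cite{BT}.

\bigskip

Theorem \ref{thm:dom} also gives homomorphisms from complex hyperbolic lattices to mapping class groups which cannot be assembled from homomorphisms to free groups and surface groups. Let $\Mod_{6,1}$ be the mapping class group of a closed surface of genus $6$ with one marked point.

\begin{thm}\label{thm:group}
There exist a torsion-free cocompact arithmetic lattice $\Gamma\subset\PU(2,1)$ and a homomorphism $\rho:\Gamma\to\Mod_{6,1}$ such that, for every subgroup $\Gamma'\subset\Gamma$ of finite index:
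\begin{enumerate}
\item the map $H^4(\Mod_{6,1},\Q)\to H^4(\Gamma',\Q)$ induced by $\rho$ is not zero;
\item the restriction of $\rho$ to $\Gamma'$ does not factor through a subgroup of a finite product of groups of cohomological dimension at most $3$.
\end{enumerate}
\end{thm}

Our moduli maps contract finitely many curves, and $\rho$ is not injective. Thus we do not answer Farb's question whether a cocompact lattice of $\PU(n,1)$, with $n\geq2$, can embed in a mapping class group \cite[Question 2.5]{Farb}. We also leave open the analogue of Theorem \ref{thm:main} in dimension $n\geq 3$.

\section{Branched coverings}\label{section:cov}

Complex manifolds are connected unless otherwise stated. A divisor is \emph{divisible by $m$} if each of its multiplicities is a multiple of $m$. This is a condition on the divisor itself, and not on its linear equivalence class.

\subsection{Lifting holomorphic maps}

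\begin{defi}\label{defi:type}
Let $N$ be a complex manifold, $D\subset N$ a smooth divisor, possibly disconnected, and $m\geq1$ an integer. A surjective holomorphic map $q:N'\to N$ of complex manifolds is a \emph{covering of type $(D,m)$} if:
\begin{itemize}
\item it is an unramified covering over $N\setminus D$;
\item every point of $D$ has a coordinate polydisc $U$, with $D\cap U=\{t_1=0\}$, such that each connected component of $q^{-1}(U)$ is isomorphic over $U$ to $\{(w,t)\in\C\times U : w^e=t_1\}$ for some $e$ dividing $m$.
\end{itemize}
\end{defi}

The degree may be infinite. We use the following form of Abhyankar's lemma.

\begin{lem}\label{lem:lift}
Let $q:N'\to N$ be a covering of type $(D,m)$. Let $f:M\to N$ be a holomorphic map from a complex manifold such that $f(M)\not\subset D$ and $f^*D$ is divisible by $m$.
\begin{enumerate}
\item If $M$ is simply connected, then $f$ lifts to a holomorphic map $M\to N'$.
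\item If $q$ is finite, there is a finite \'etale covering $M'\to M$ whose composition with $f$ lifts to a holomorphic map $M'\to N'$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\widehat M$ be the normalization of $M\times_NN'$. It suffices to show that $\widehat M\to M$ is an unramified covering, since a connected component of $\widehat M$ then gives both assertions. This is clear over $M\setminus f^{-1}(D)$.

Let $z\in f^{-1}(D)$ and let $U$ be a polydisc around $f(z)$ as in Definition \ref{defi:type}. On a small ball $V$ around $z$, we can write $t_1\circ f=h^m$ with $h$ holomorphic and not identically zero. The pull-back to $V$ of a component of $q^{-1}(U)$ is $\{w^e=h^m\}$. It is the union of the $e$ distinct graphs $w=\zeta h^{m/e}$, where $\zeta^e=1$. Its normalization is a disjoint union of copies of $V$.
\end{proof}

\subsection{From an elliptic curve to a curve of genus two}

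Let $T$ be an elliptic curve with origin $0$. Choose an isogeny $T'\to T$ of degree $2$, and a double covering $C\to T'$ branched exactly over the two points of its kernel. Then $C$ has genus $2$, and the composition $q:C\to T$ is a finite covering of type $(\{0\},2)$. Let $\Delta\subset C\times C$ be the diagonal.

\begin{prop}\label{prop:genus2}
Let $Y_1$ be a smooth projective surface and let $u,v:Y_1\to T$ be morphisms such that:
\begin{enumerate}
\item $(u,v):Y_1\to T\times T$ is surjective;
\item the divisors $u^*(0)$, $v^*(0)$ and $(u-v)^*(0)$ are divisible by $2$;
\item the set $u^{-1}(0)\cap v^{-1}(0)$ is finite.
\end{enumerate}
Then there exist a finite \'etale covering $Y_2\to Y_1$ and a surjective morphism $f:Y_2\to C\times C$ such that $f^*\Delta$ is divisible by $2$.
\end{prop}

\begin{proof}
The three hypotheses are preserved by finite \'etale coverings, and we keep the names $u,v$ for the pulled-back maps. Two applications of Lemma \ref{lem:lift} give a finite \'etale covering $Y_2\to Y_1$ and morphisms $f_1,f_2:Y_2\to C$ with $q\circ f_1=u$ and $q\circ f_2=v$. By the first hypothesis, the image of $f:=(f_1,f_2)$ has dimension $2$, so $f$ is surjective.

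Let $Z$ be an irreducible component of $f^*\Delta$. We have $u=v$ on $Z$. By the third hypothesis, there is a point $z\in Z$ with $u(z)\neq0$. Then $q$ is a local biholomorphism at $f_1(z)=f_2(z)$. So, near $f(z)$, the divisor $\Delta$ is the pull-back by $q\times q$ of the diagonal of $T\times T$. It follows that $f^*\Delta=(u-v)^*(0)$ near $z$. By the second hypothesis, the multiplicity of $Z$ is even.
\end{proof}

\section{A Deligne--Mostow surface}\label{section:dm}

In this section, we find a compact ball quotient which satisfies the hypotheses of Proposition \ref{prop:genus2}.

\subsection{Uniformization}

Let $\mu_1,\dots,\mu_5$ be rational numbers in $(0,1)$ with sum $2$, no subfamily of which has sum $1$. A configuration $(p_1,\dots,p_5)\in(\Pl)^5$ is \emph{stable} if $\sum_{p_i=p}\mu_i<1$ for every $p\in\Pl$. The quotient $Q$ of the set of stable configurations by $\PGL_2(\C)$ is a smooth projective surface. When $i\neq j$ and $\mu_i+\mu_j<1$, we write $D_{ij}\subset Q$ for the curve $\{p_i=p_j\}$, and we set
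\[n_{ij}:=(1-\mu_i-\mu_j)^{-1}.\]

\begin{thm}[{\cite[\S\S 10--12]{DM}, see also \cite{Thu}}]\label{thm:dm}
Suppose that all the $n_{ij}$ are integers. Then there exist a cocompact lattice $\Gamma_0\subset\PU(2,1)$ and a holomorphic map $\pi:\B^2\to Q$ which induces an isomorphism $\Gamma_0\backslash\B^2\cong Q$. The map $\pi$ is unramified over the complement of the curves $D_{ij}$, and every irreducible component of $\pi^*D_{ij}$ has multiplicity $n_{ij}$.

Moreover, let $\delta$ be the least common denominator of the $\mu_i$. The lattice $\Gamma_0$ is arithmetic if, for every $k$ prime to $\delta$ with $1<k<\delta-1$, the fractional parts of the numbers $k\mu_i$ have sum $1$ or $4$.
\end{thm}

From now on, we take
\[(\mu_1,\dots,\mu_5)=\tfrac1{12}(5,5,8,3,3).\]
No subfamily has sum $1$. The minimal sets of indices of total weight greater than $1$ are $\{1,3\}$, $\{2,3\}$, $\{1,2,4\}$, $\{1,2,5\}$ and $\{3,4,5\}$.

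\begin{lem}\label{lem:table}
The surface $Q$ is the blow-up of $\Pl\times\Pl$ at $(\infty,\infty)$. If $x,y$ denote the two coordinates, the curves $D_{ij}$ and the numbers $n_{ij}$ are as follows.
\begin{center}
\begin{tabular}{c|l|c}
curve & description & $n_{ij}$\\ \hline
$D_{14},D_{24},D_{15},D_{25}$ & $x=0$, $x=1$, $y=0$, $y=1$ & $3$\\
$D_{34},D_{35}$ & strict transforms of $x=\infty$, $y=\infty$ & $12$\\
$D_{45}$ & strict transform of $x=y$ & $2$\\
$D_{12}$ & exceptional curve & $6$
\end{tabular}
\end{center}
\end{lem}

\begin{proof}
In a stable configuration, $p_3$ differs from $p_1$ and $p_2$. So we can normalize $(p_1,p_2,p_3)=(0,\varepsilon,\infty)$ with $\varepsilon\in\C$, which leaves the action of $\C^*$ by homotheties. Stability now means
\[(\varepsilon,p_4)\neq(0,0),\qquad(\varepsilon,p_5)\neq(0,0),\qquad(p_4,p_5)\neq(\infty,\infty).\]
Therefore $x:=p_4/\varepsilon$ and $y:=p_5/\varepsilon$ define a morphism $Q\to\Pl\times\Pl$. It maps the open set $\{\varepsilon\neq0\}$ isomorphically onto the complement of $(\infty,\infty)$.

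The curve $D_{12}=\{\varepsilon=0\}$ lies in the open set $\{p_4\neq0,\ p_5\neq0\}$. In the coordinates $(\varepsilon,1/p_4,1/p_5)$, this open set is the quotient of $\C\times(\C^2\setminus\{0\})$ by $\C^*$ acting with weights $(1,-1,-1)$. On it we have $(1/x,1/y)=(\varepsilon/p_4,\varepsilon/p_5)$, which is the blow-up of $\C^2$ at the origin. The table follows.
\end{proof}

Hence Theorem \ref{thm:dm} applies. For $k=5$ and $k=7$, the fractional parts of the $k\mu_i$ are $\frac1{12}(1,1,4,3,3)$ and $\frac1{12}(11,11,8,9,9)$, so $\Gamma_0$ is arithmetic. We also write $x,y:\B^2\to\Pl$ for the compositions of the two coordinates with $\pi$.

\subsection{Lifts to the complex plane}

Set
\[\omega:=e^{2\pi i/3},\qquad\theta:=1-\omega,\qquad\Lambda:=\theta\,\Z[\omega],\qquad T:=\C/\Lambda.\]
Let $G$ be the group of the maps $z\mapsto\omega^kz+\lambda$, with $k\in\Z$ and $\lambda\in\Lambda$. The points of $\C$ with non-trivial stabilizer in $G$ are those of $\Z[\omega]$. Their stabilizers have order $3$, and they form three orbits, namely the classes of $\Z[\omega]$ modulo $\Lambda$. By the Riemann--Hurwitz formula, $G\backslash\C$ is isomorphic to $\Pl$. We normalize the quotient map $\varphi:\C\to\Pl$ by
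\begin{equation}\label{eq:phi}
\varphi^{-1}(0)=\Lambda,\qquad\varphi^{-1}(1)=1+\Lambda,\qquad\varphi^{-1}(\infty)=-1+\Lambda.
\end{equation}
It is a covering of type $(\{0,1,\infty\},3)$.

\bigskip

By Lemma \ref{lem:table}, we have on $\B^2$:
\[x^*(0)=\pi^*D_{14},\qquad x^*(1)=\pi^*D_{24},\qquad x^*(\infty)=\pi^*D_{34}+\pi^*D_{12}.\]
The multiplicities of these divisors are $3$, $12$ or $6$, and the same holds for $y$. By Lemma \ref{lem:lift}, there are holomorphic functions $\xi,\eta:\B^2\to\C$ such that
\[\varphi\circ\xi=x,\qquad\varphi\circ\eta=y.\]
The lifts of $x$ are exactly the functions $\gamma\circ\xi$ with $\gamma\in G$, and these are pairwise distinct. This holds near a point where $x\notin\{0,1,\infty\}$, and hence everywhere by analytic continuation. The same is true for $y$.

\begin{lem}\label{lem:even}
For every $\gamma\in G$, each irreducible component of the zero divisor of $\eta-\gamma\circ\xi$ has multiplicity $2$.
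\end{lem}

\begin{proof}
Since $\xi$ is an arbitrary lift of $x$, we may assume that $\gamma$ is the identity. The function $\eta-\xi$ is not identically zero because $x\neq y$. Let $Z$ be an irreducible component of its zero divisor. We have $x=y$ on $Z$, and the fibers of $\pi$ are discrete. So $\pi$ restricts to a non-constant map from $Z$ to $D_{45}$ or to $D_{12}$.

Suppose that $\pi(Z)\subset D_{45}$. Choose $z\in Z$ with $x(z)\notin\{0,1,\infty\}$. Then $\varphi$ is a local biholomorphism at $\xi(z)=\eta(z)$, so $\eta-\xi$ and $y-x$ differ by a unit near $z$. The function $y-x$ vanishes along $Z$ to order $n_{45}=2$.

Suppose that $\pi(Z)\subset D_{12}$, and let $z\in Z$. The point $\xi(z)=\eta(z)$ lies in $\varphi^{-1}(\infty)$. Choose a local coordinate $t$ centered at this point such that $1/\varphi=t^3$. Near $z$, set $a:=t\circ\xi$ and $b:=t\circ\eta$. Then
\[a^3=\frac1x,\qquad b^3=\frac1y,\qquad(b-a)(b-\omega a)(b-\omega^2a)=\frac1y-\frac1x.\]
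On $Q$, each of the three right-hand sides vanishes to order $1$ along the exceptional curve. On $\B^2$, each of them therefore vanishes to order $n_{12}=6$ along $Z$. By the first two equalities, $a$ and $b$ vanish to order $2$ along $Z$. So the three factors $b-\omega^ka$ vanish to order at least $2$, and by the third equality they vanish to order exactly $2$. Finally, $\eta-\xi$ and $b-a$ differ by a unit near $z$.
\end{proof}

\subsection{Two morphisms to an elliptic curve}

Define holomorphic functions on $\B^2$ by
\begin{equation}\label{eq:uv}
\tilde u:=\frac1\theta(\eta-\xi),\qquad\tilde v:=-\frac\omega\theta(\eta-\omega\xi).
\end{equation}
Using $1+\omega+\omega^2=0$, we get
\begin{equation}\label{eq:diff}
\tilde u-\tilde v=-\frac{\omega^2}\theta(\eta-\omega^2\xi).
\end{equation}
The inverse of the linear substitution (\ref{eq:uv}) has coefficients in $\Z[\omega]$:
\begin{equation}\label{eq:inv}
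\xi=-\tilde u-\omega^2\tilde v,\qquad\eta=-\omega\tilde u-\omega^2\tilde v.
\end{equation}

\begin{prop}\label{prop:uv}
There is a torsion-free subgroup $\Gamma_1\subset\Gamma_0$ of finite index such that $\tilde u$ and $\tilde v$ induce morphisms $u,v$ from $Y_1:=\Gamma_1\backslash\B^2$ to $T$. These morphisms satisfy the three hypotheses of Proposition \ref{prop:genus2}.
\end{prop}

\begin{proof}
For $\sigma\in\Gamma_0$, the functions $\xi\circ\sigma$ and $\eta\circ\sigma$ are lifts of $x$ and $y$. So there are unique elements $\chi_1(\sigma),\chi_2(\sigma)\in G$ with
\[\xi\circ\sigma=\chi_1(\sigma)\circ\xi,\qquad\eta\circ\sigma=\chi_2(\sigma)\circ\eta.\]
By uniqueness, $\chi_1$ and $\chi_2$ are homomorphisms. The translations by elements of $\theta\Lambda$ form a subgroup $G'$ of finite index in $G$. By Selberg's lemma, $\chi_1^{-1}(G')\cap\chi_2^{-1}(G')$ has a torsion-free subgroup $\Gamma_1$ of finite index. By (\ref{eq:uv}), an element of $\Gamma_1$ changes $\tilde u$ and $\tilde v$ by constants which belong to $\Lambda$. So these functions induce holomorphic maps $u,v:Y_1\to T$, which are morphisms since $Y_1$ is projective. We check the hypotheses in order.

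\begin{enumerate}
\item The map $(x,y)$ has generic rank $2$. Hence so do $(\xi,\eta)$ and $(\tilde u,\tilde v)$. As $Y_1$ is compact, $(u,v)$ is surjective.

\item The pull-back of $u^*(0)$ to $\B^2$ is the sum over $\lambda\in\Lambda$ of the zero divisors of $\tilde u-\lambda$, and similarly for $v$ and $u-v$. By (\ref{eq:uv}) and (\ref{eq:diff}), each of the functions $\tilde u-\lambda$, $\tilde v-\lambda$ and $\tilde u-\tilde v-\lambda$ is a non-zero constant multiple of $\eta-(\omega^k\xi+\lambda')$, for some $k\in\{0,1,2\}$ and some $\lambda'\in\theta\Lambda\subset\Lambda$. Lemma \ref{lem:even} shows that their zero divisors are divisible by $2$. Since $\B^2\to Y_1$ is unramified, so are $u^*(0)$, $v^*(0)$ and $(u-v)^*(0)$.

\item Let $z\in\B^2$ be such that $\tilde u(z)$ and $\tilde v(z)$ belong to $\Lambda$. By (\ref{eq:inv}), $\xi(z)$ and $\eta(z)$ belong to $\Lambda$. By (\ref{eq:phi}), $x(z)=y(z)=0$. The only point of $\Pl\times\Pl$ which is blown up in $Q$ is $(\infty,\infty)$, so these equations define a single point of $Q$. Thus $u^{-1}(0)\cap v^{-1}(0)$ is contained in one fiber of the finite morphism $Y_1\to Q$.\qedhere
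\end{enumerate}
\end{proof}

The division by $\theta$ in (\ref{eq:uv}) is needed for the last step. Without it, both maps would vanish on the curves of $Y_1$ which lie over $D_{12}$.

\bigskip

Propositions \ref{prop:uv} and \ref{prop:genus2} together give the following result.

\begin{cor}\label{cor:diag}
There exist a smooth projective curve $C$ of genus $2$, an arithmetic compact ball quotient $Y_2$ of dimension $2$ and a surjective morphism $f:Y_2\to C\times C$ such that $f^*\Delta$ is divisible by $2$.
\end{cor}

\section{The Kodaira--Parshin construction}\label{section:parshin}

The construction of this section is classical \cite{Kod,Par}, and so is its iteration (see \cite[Chapter 2]{HM}). We give the details because we need to control the ramification.

\bigskip

For $h\geq2$, the fundamental group of a once-punctured closed surface of genus $h$ is a free group $\Phi_h$. We choose a basis $a_1,b_1,\dots,a_h,b_h$ such that $\ell:=\prod_i[a_i,b_i]$ is a loop around the puncture, where $[a,b]=aba^{-1}b^{-1}$. We write $\Sy_d$ for the symmetric group, and $M_{h,1}$ for the coarse moduli space of pointed curves of genus $h$.

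\begin{prop}\label{prop:parshin}
Let $\mathcal C\to S$ be a family of curves of genus $h\geq2$ over a smooth projective variety, with a section $s$. Suppose that the associated morphism $S\to M_{h,1}$ has finite fibers. Let $d\geq3$ and let $\alpha:\Phi_h\to\Sy_d$ be a surjective homomorphism with $\alpha(\ell)\neq1$. Let $e_1,\dots,e_k$ be the lengths of the cycles of $\alpha(\ell)$, and let $m$ be its order. Then there exist:
\begin{itemize}
\item a finite \'etale covering $S'\to S$;
\item a family of curves $\mathcal C'\to S'$ of genus $h'$, where
\[2h'-2=d(2h-2)+\sum_{i=1}^k(e_i-1),\]
such that $S'\to M_{h'}$ has finite fibers;
\item a finite $S'$-morphism $\mathcal C'\to S'\times_S\mathcal C$ which is a covering of type $(D,m)$, where $D$ is the image of the section induced by $s$.
\end{itemize}
\end{prop}

\begin{proof}
The map $\mathcal C^\circ:=\mathcal C\setminus s(S)\to S$ is a locally trivial topological fibration. We identify the fundamental group of a fiber with $\Phi_h$, and we set $\Pi:=\pi_1(\mathcal C^\circ)$. The image of $\pi_2(S)$ in $\Phi_h$ is central, hence trivial. So we have an exact sequence
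\[1\to\Phi_h\to\Pi\to\pi_1(S)\to1.\]
Let $H\subset\Phi_h$ be the inverse image under $\alpha$ of the stabilizer of a letter. It has index $d$, and it is its own normalizer in $\Phi_h$ because $\alpha$ is surjective and $d\geq3$. Let $\Pi'$ be the normalizer of $H$ in $\Pi$, so that $\Pi'\cap\Phi_h=H$. As $\Phi_h$ has finitely many subgroups of index $d$, the index of $\Pi'$ in $\Pi$ is finite.

Let $S'\to S$ be the finite \'etale covering defined by the image of $\Pi'$ in $\pi_1(S)$. The fundamental group of $S'\times_S\mathcal C^\circ$ is $\Pi'\Phi_h$, in which $\Pi'$ has index $d$. So $\Pi'$ defines an unramified covering of $S'\times_S\mathcal C^\circ$ of degree $d$. Over each point of $S'$, this covering is connected and its monodromy around the puncture is conjugate to $\alpha(\ell)$.

Near a point of $D$, choose coordinates $(t_1,\dots,t_n)$ such that $D=\{t_1=0\}$ and $(t_2,\dots,t_n)$ are coordinates on $S'$. Over a punctured polydisc, the covering is the disjoint union of the coverings $w^{e_i}=t_1$. Adding the divisors $\{w=0\}$, we obtain a compact complex manifold $\mathcal C'$ and a finite covering $\mathcal C'\to S'\times_S\mathcal C$ of type $(D,m)$. The manifold $\mathcal C'$ is projective because it is finite over a projective variety. The coordinates $(w,t_2,\dots,t_n)$ show that $\mathcal C'\to S'$ is a submersion along the added divisors, and it is one elsewhere too. So it is a family of curves, whose genus is given by the Riemann--Hurwitz formula.

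By the theorem of de Franchis and Severi (see \cite{Kani}), a smooth projective curve has only finitely many non-constant morphisms to smooth projective curves of genus at least $2$, up to isomorphism of the target. Let $z'\in S'$ lie over $z\in S$. Then $s(z)$ is the unique branch point of $\mathcal C'_{z'}\to\mathcal C_z$. So the isomorphism class of $\mathcal C'_{z'}$ leaves finitely many possibilities for that of $(\mathcal C_z,s(z))$, hence for $z$, and hence for $z'$.
\end{proof}

\begin{cor}\label{cor:first}
Let $C$ be a smooth projective curve of genus $2$. There is a Kodaira fibration $X\to B$ with fibers of genus $6$ which admits a finite covering map $X\to C\times C$ of type $(\Delta,2)$.
\end{cor}

\begin{proof}
Define $\alpha:\Phi_2\to\Sy_4$ by
\[\alpha(a_1)=(1\,2\,3\,4),\qquad\alpha(b_1)=(1\,3),\qquad\alpha(a_2)=(1\,2),\qquad\alpha(b_2)=1.\]
It is surjective, and $\alpha(\ell)=(1\,3)(2\,4)$. Consider the first projection $C\times C\to C$ with its diagonal section. The morphism $C\to M_{2,1}$ has finite fibers since $\Aut(C)$ is finite. Proposition \ref{prop:parshin} gives a finite \'etale covering $B\to C$ and a Kodaira fibration $X\to B$ with fibers of genus $6$. It also gives a finite covering $X\to B\times C$ of type $(D,2)$, where $D$ is the graph of $B\to C$. This graph is the inverse image of $\Delta$ under the finite \'etale morphism $B\times C\to C\times C$. So the composition $X\to C\times C$ has type $(\Delta,2)$.
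\end{proof}

Let $X\to B$ be a Kodaira fibration with fibers of genus $6$. The first projection $X\times_BX\to X$, with its diagonal section, is a family of pointed curves. It defines a morphism
\begin{equation}\label{eq:taut}
\tau:X\to M_{6,1}.
\end{equation}
The fibers of $\tau$ are finite, because $B\to M_6$ has finite fibers and curves of genus $6$ have finite automorphism groups.

\begin{cor}\label{cor:second}
Let $X\to B$ be a Kodaira fibration with fibers of genus $6$. Let $r\geq1$ and $d\geq2r+1$ be integers. Then some finite \'etale covering of $X$ carries a family of curves of genus $5d+r+1$ whose moduli map has finite fibers.
\end{cor}

\begin{proof}
Let $c\in\Sy_d$ be a cycle of length $2r+1$. Define $\alpha:\Phi_6\to\Sy_d$ by sending $a_1$ to $c$, $b_1$ to a permutation which conjugates $c^{-1}$ to $c$, the elements $a_2,a_3$ to two generators of $\Sy_d$, and the other elements of the basis to $1$. Then $\alpha$ is surjective, and $\alpha(\ell)=c^2$ is a cycle of length $2r+1$. We apply Proposition \ref{prop:parshin} to $X\times_BX\to X$ with its diagonal section. The resulting genus $h'$ satisfies $2h'-2=10d+2r$.
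\end{proof}

\section{Families of curves over ball quotients}

We now deduce the theorems of the introduction.

\subsection{Construction of the families}

\begin{proof}[Proof (of Theorem \ref{thm:dom})]
Let $f:Y_2\to C\times C$ be given by Corollary \ref{cor:diag}, and let $X\to C\times C$ be given by Corollary \ref{cor:first}. By Lemma \ref{lem:lift}, there exist a finite \'etale covering $Y\to Y_2$ and a morphism $F:Y\to X$ which lifts $f$. The surface $Y$ is again an arithmetic compact ball quotient. Since $f$ is surjective, the image of $F$ has dimension $2$, so $F$ is surjective.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{thm:main})]
We first write $g=5d+r+1$ with $r\geq1$ and $d\geq2r+1$. For $g=17$, we take $(d,r)=(3,1)$. For $g\geq57$, the Euclidean division $g-2=5d+(r-1)$ gives $1\leq r\leq5$ and $d\geq11$.

Let $F:Y\to X$ be as in Theorem \ref{thm:dom}. By Corollary \ref{cor:second}, a finite \'etale covering $X'$ of $X$ carries a family of curves of genus $g$ such that $X'\to M_g$ has finite fibers. Let $Y'$ be a connected component of $Y\times_XX'$. It is a finite \'etale covering of $Y$, hence an arithmetic compact ball quotient, and it maps onto $X'$. The pull-back of the family to $Y'$ has the same image in $M_g$ as the family over $X'$. This image has dimension $2$.
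\end{proof}

\subsection{The monodromy}

Let $F:Y\to X$ be as in Theorem \ref{thm:dom}, with $Y=\Gamma\backslash\B^2$. We define $\rho$ as the composition
\[\Gamma=\pi_1(Y)\longrightarrow\pi_1(X)\longrightarrow\Mod_{6,1},\]
where the second map is the monodromy of the pointed family $X\times_BX\to X$.

\bigskip

Let $\Sigma$ be the fundamental group of a fiber of $X\to B$. Over this fiber, the curve is fixed and only the marked point moves. So the monodromy identifies $\Sigma$ with the point-pushing subgroup, which is normal in $\Mod_{6,1}$. By the Dehn--Nielsen--Baer theorem, the action of $\Mod_{6,1}$ on $\Sigma$ by conjugation is faithful. We refer to \cite[Chapters 4 and 8]{FMar} for these facts.

\begin{proof}[Proof (of Theorem \ref{thm:group})]
Let $\Gamma'\subset\Gamma$ have finite index, and set $Y':=\Gamma'\backslash\B^2$.

\begin{enumerate}
\item Let $\psi:Y'\to M_{6,1}$ be the composition of $Y'\to X$ with the morphism $\tau$ of (\ref{eq:taut}). Its image is a projective surface. If $L$ is an ample line bundle on the quasiprojective variety $M_{6,1}$, we thus have $\int_{Y'}\psi^*c_1(L)^2>0$. The ball and the Teichm\"uller space are contractible, and $\Gamma'$ and $\Mod_{6,1}$ act on them properly discontinuously. So the rational cohomology of $Y'$ is that of $\Gamma'$, and the rational cohomology of $M_{6,1}$ is that of $\Mod_{6,1}$. Under these identifications $\psi^*=\rho^*$, which proves the first assertion.

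\item Set $R:=\rho(\Gamma')$ and $\Sigma':=\Sigma\cap R$. Since $Y'\to X$ is a surjective morphism of smooth projective varieties, the image of $\Gamma'$ has finite index in $\pi_1(X)$. So $\Sigma'$ has finite index in $\Sigma$. It is also normal in $R$.

We claim that two non-trivial normal subgroups $N,N'$ of $R$ never commute. Roots are unique in $\Sigma$, so an automorphism of $\Sigma$ which fixes $\Sigma'$ pointwise is the identity. Hence the centralizer of $\Sigma'$ in $\Mod_{6,1}$ is trivial. Therefore $N\cap\Sigma'$, which contains $[N,\Sigma']$, is not trivial, and neither is $N'\cap\Sigma'$. In the surface group $\Sigma'$, the centralizer of a non-trivial element is cyclic, and no non-trivial normal subgroup is cyclic. So $N\cap\Sigma'$ and $N'\cap\Sigma'$ do not commute, which proves the claim.

It follows that if two normal subgroups $K,K'$ of $\Gamma'$ are not contained in $\ker\rho$, then neither is $K\cap K'$, since it contains $[K,K']$.

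Suppose now that $\rho|_{\Gamma'}$ factors through a subgroup of $G_1\times\dots\times G_k$, where each $G_i$ has cohomological dimension at most $3$. Let $K_i$ be the kernel of $\Gamma'\to G_i$. Then $K_1\cap\dots\cap K_k\subset\ker\rho$. By the previous paragraph and induction on $k$, some $K_i$ is contained in $\ker\rho$. So $\rho|_{\Gamma'}$ factors through $\Gamma'/K_i$, which is a subgroup of $G_i$. But then $H^4(\Gamma'/K_i,\Q)=0$, which contradicts the first assertion.\qedhere
\end{enumerate}
\end{proof}

Finally, we justify the limitation stated in the introduction. The maps $x$ and $y$ are constant on every irreducible curve of $Y$ which lies over $D_{12}$, so $F$ contracts these curves. The fundamental group of such a curve has infinite image in $\Gamma$, because $\B^2$ contains no compact curve. This image lies in the kernel of $\rho$.

\end{document}
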